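\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\W}{\mathbb W}
\newcommand{\g}{\mathfrak g}
\newcommand{\ml}{\mathfrak m}
\newcommand{\nl}{\mathfrak n}
\newcommand{\ol}{\mathfrak o}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}
\newcommand{\calH}{\mathcal H}
\newcommand{\tP}{\widetilde P}
\newcommand{\tR}{\widetilde R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\fin}{\mathrm{fin}}

\begin{document}

\title[The spectral side of the infinitesimal trace formulae]{The spectral side of the infinitesimal trace formulae for unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an automorphic spectral expansion, valid for all test functions, of the trace formula for the Lie algebra of a unitary group and of the infinitesimal Jacquet--Rallis trace formula. A cuspidal representation $\pi$ enters with a real coefficient which is, up to a constant, a square root of the central value $L(1/2,\pi)$. These formulae therefore compute sums of signed square roots of central values, in every rank. For definite unitary groups we make the identity explicit, and we show that the sum over the forms of a given weight has nearly square-root cancellation.
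\end{abstract}
\maketitle

\section{Introduction}

\subsection{Context}
Let $E/F$ be a quadratic extension of number fields and $\A$ the adele ring of $F$. Let $W$ be a non-degenerate Hermitian space of dimension $n$ over $E$, with unitary group $G$ and Lie algebra $\g$. Let $U$ be either $G$ (the \emph{absolute case}) or the unitary group of a non-degenerate hyperplane of $W$ (the \emph{relative case}). Write $[U]=U(F)\backslash U(\A)$ and consider the formal integral
\begin{equation}\label{eq:formal}
\int_{[U]}k_f(x)\,dx,\qquad k_f(x)=\sum_{X\in\g(F)}f(x^{-1}Xx),\qquad f\in\calS(\g(\A)).
\end{equation}
It was regularized by Chaudouard \cite{Ch} in the absolute case and by Zydor \cite{Zy} in the relative case. The outcome is a sum $\sum_\ol J_\ol^T(f)$ over geometric classes, depending on a truncation parameter $T$. Zydor's formula was a step in the approach of Jacquet and Rallis \cite{JR} to the Gan--Gross--Prasad and Ichino--Ikeda conjectures, which are now theorems for these groups \cite{BLZZ,BCZ}.

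Unlike the trace formulae for groups, these two formulae contain no automorphic forms. What is called their spectral side is the geometric side evaluated on the Fourier transform of $f$. We show that they also have a spectral side in the usual sense, and that its coefficients are square roots of central $L$-values.

Two degenerate cases are known. If $E=F\times F$, then $G=\mathrm{GL}_n$ is open in $\g$, and the theory of Godement and Jacquet \cite{GJ} relates \eqref{eq:formal} to standard $L$-functions. If $n=1$, then \eqref{eq:formal} is a value of Jacobi's theta function. Rodriguez Villegas and Zagier \cite{RVZ} expressed square roots of central Hecke $L$-values by such values, and Yang \cite{Yan} explained this by the dual pair $U(1)\times U(1)$. Our starting point is the same pair in rank $n$. Theta kernels have been inserted in relative trace formulae by Mao and Rallis \cite{MR}, and a local link between dual pairs and invariant analysis on Lie algebras is due to Przebinda \cite{Pr}. We know of no earlier automorphic expansion of \eqref{eq:formal} for unitary groups of general rank.

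\subsection{Our results}
The algebra $\mathrm{End}_E(W)$ is a symplectic space over $F$, on which $G\times G$ acts as a dual pair. The subspace $\g$ is Lagrangian and stable under the diagonal. The Weil representation $\omega$ of $G(\A)\times G(\A)$ can thus be realized on $\calS(\g(\A))$, in such a way that the theta kernel
\[
K_f(x,y)=\sum_{X\in\g(F)}(\omega(x,y)f)(X)
\]
satisfies $K_f(x,x)=k_f(x)$. So in the absolute case \eqref{eq:formal} is the trace of the theta lift $\Theta(f)$ from $G$ to itself.

We show in paragraph \ref{par:kernels} that the parabolic terms of the truncation also extend off the diagonal. They can then be decomposed along the cuspidal data $\chi$ of $G\times G$, which gives truncated kernels $k^T_{f,\chi}$.

\begin{theo}[cf. \ref{thm:conv} and \ref{thm:TF}]
For all $f\in\calS(\g(\A))$ and all sufficiently regular $T$ we have $\sum_\chi\int_{[U]}|k^T_{f,\chi}|<\infty$. The integrals $J_\chi^T(f)=\int_{[U]}k^T_{f,\chi}$ satisfy
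\[
\sum_\ol J^T_\ol(f)=\sum_\chi J^T_\chi(f).
\]
They are polynomials in $T$ in the absolute case. In the relative case they are polynomial-exponentials with constant purely polynomial parts $J_\chi(f)$, and Zydor's invariant distribution $\sum_\ol J_\ol$ equals $\sum_\chi J_\chi$.
\end{theo}

Section \ref{sec:cusp} evaluates the cuspidal terms. Call a cuspidal representation $\pi$ of $G(\A)$ \emph{$\theta$-fixed} if for every place $v$ there is a non-zero equivariant map $B_v:\omega_v\to\pi_v\otimes\pi_v^\vee$. This is automatic at split places, and at unramified places where $\pi_v$ is unramified. Let $L(s,\pi)$ be the complete standard $L$-function, twisted by the inverse of the splitting character of $\omega$.

\begin{theo}[cf. \ref{thm:sqrt}]
Suppose that $W$ is anisotropic, or that $\pi$ is generic at some finite split place. If $\pi$ is $\theta$-fixed, its isotypic space is a sum of copies of $\pi$ on each of which
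\[
\Theta(f)=\lambda(\pi)\bigotimes_vB_v(f_v),\qquad \lambda(\pi)\in\mathbb R,\qquad \lambda(\pi)^2=c\,|L(\tfrac12,\pi)|.
\]
Here $c>0$ does not depend on $\pi$, and $B_v$ is normalized in terms of $\pi_v$ alone.
\end{theo}

The value of $\lambda(\pi)^2$ comes from the Rallis inner product formula. The trace formula adds control of the sign. The map $B_v$ is canonical at unramified places and canonical up to sign elsewhere, so $\lambda(\pi)\lambda(\pi')$ involves no choice of signs when $\pi$ and $\pi'$ have the same components at the remaining places. For anisotropic $W$ the absolute formula reads
\begin{equation}\label{eq:main}
\int_{[G]}\sum_{X\in\g(F)}f(x^{-1}Xx)\,dx=\sum_{\pi\ \theta\text{-fixed}}\lambda(\pi)\prod_v\tr B_v(f_v).
\end{equation}
In the relative formula, a pair of tempered cuspidal representations $(\pi,\sigma)$ of $G$ and $U$, with $\pi$ $\theta$-fixed, enters through $\lambda(\pi)L(\frac12,\pi\times\sigma)/L(1,\pi\times\sigma,\mathrm{Ad})$ (Corollary \ref{cor:GGP}).

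In section \ref{sec:def} we take $F=\mathbb Q$ and $W$ positive definite. The archimedean components which occur are representations $\tau_\mu$ indexed by partitions $\mu$ with at most $n$ parts. Fix the finite part $f^\infty$ of $f$ and put
\[
S_\mu=\sum_{\pi_\infty=\tau_\mu}\lambda_\fin(\pi)\prod_p\tr B_p(f_p),
\]
where $\lambda_\fin(\pi)$ is the signed square root with its gamma factor removed.

\begin{theo}[cf. \ref{thm:def}]
The sum $S_\mu$ is an average of sums, over lattices of Hermitian matrices, of the function
\[
\det\big(h_{\mu_i+n-i}(x_j)\big)\Big/\prod_{i<j}(x_i-x_j),
\]
where the $x_j$ are the eigenvalues and the $h_l$ are the Hermite functions. With $k=\mu_1+n$ we have
\[
S_\mu\ll k^{n^2/4}.
\]
If $f^\infty(0)\ne0$, the exponent cannot be lowered below $n(n-2)/4$.
\end{theo}

For comparison, the space of forms of fixed level and weight $\mu$ has dimension of order $k^{n(n-1)/2}$ when $\mu$ stays away from the walls. For $n\ge3$ the bound is therefore stronger, by a power of $k$, than what the Lindel\"of hypothesis would give term by term. We deduce in Corollary \ref{cor:signs} that the signs are equidistributed in suitable families when $n\geq4$.

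Our expansion is a coarse one: we do not express the non-cuspidal terms by means of Eisenstein series.

\section{Prolegomena}

\subsection{Preliminaries for the trace formula}
We use the notation of \cite[\S2]{Zy}. Fix a minimal parabolic subgroup of $U$ and an admissible maximal compact subgroup $\mathbf K$ of $U(\A)$. Parabolic subgroups $P=M_PN_P$ of $U$ are always standard. We have the split center $A_P$ of $M_P$, its dimension $d_P$, the group $A_P^\infty$, the map $H_P:U(\A)\to\mathfrak a_P$, the sets of simple roots $\Delta_P^Q$ and Arthur's functions $\hat\tau_P^Q$. For $a\in A_P^\infty$ we write $a^\alpha=e^{\alpha(H_P(a))}$.

The group $P$ is the stabilizer of an isotropic flag, and $\tP$ denotes the stabilizer in $G$ of the same flag. In the absolute case $\tP=P$. In both cases $A_{\tP}=A_P$, and each simple root of $\tP$ is a simple root of $P$ or half of one \cite[Lemme 2.7]{Zy}. We put $\underline\rho_P=2(\rho_{\tP}-\rho_P)$.

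The groups $G(\A)$ and $U(\A)$ carry their Tamagawa measures. We factor them so that hyperspecial subgroups have volume $1$ at the unramified places. Adelic quotients of unipotent groups have volume $1$.

\subsection{The Weil representation}
Fix a non-trivial character $\psi$ of $F\backslash\A$, an element $\delta\in E^\times$ of trace zero, and a unitary Hecke character $\xi$ of $E$ with $\xi|_{\A^\times}=\eta^n$. Here $\eta$ is the quadratic character of $E/F$.

Let $\W=\mathrm{End}_E(W)=\g\oplus\delta\g$, with adjunction $w\mapsto w^*$. Thus $(X+\delta Y)^*=-X+\delta Y$ for $X,Y\in\g$. For $w=X+\delta Y$ and $w'=X'+\delta Y'$ put
\[
\langle\!\langle w,w'\rangle\!\rangle=\frac1{2\delta}\tr(w'^*w-w^*w')=\tr(XY'-YX').
\]
This symplectic form is invariant under $w\mapsto gwg'^{-1}$ for $g,g'\in G$, and we obtain the dual pair $U(W)\times U(W^\vee)$. The Heisenberg group acts on $\calS(\g(\A))$ by
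\[
\calH(X_0+\delta Y_0)f(X)=\psi\big(\tr XY_0+\tfrac12\tr X_0Y_0\big)f(X+X_0).
\]
Kudla's splitting \cite{Ku} attached to $\xi$ gives a unitary representation $g\mapsto\omega(g,1)$ of the first factor. It satisfies $\omega(g,1)\calH(w)\omega(g,1)^{-1}=\calH(gw)$, and $G(F)$ preserves the distribution $\vartheta(f)=\sum_{X\in\g(F)}f(X)$.

We define the action of the second factor by requiring that
\begin{equation}\label{eq:diag}
\omega(g,g)f(X)=f(g^{-1}Xg),
\end{equation}
that is, $\omega(1,g)=\omega(g,1)^{-1}\omega(g,g)$. This operator lifts $w\mapsto wg^{-1}$. Lifts of commuting symplectic transformations commute \cite[Ch.~2]{MVW}, so $\omega$ is a representation of $G(\A)^2$, and $G(F)^2$ preserves $\vartheta$. It is the usual Weil representation, up to a unitary automorphic character of the second factor. The same definitions give local representations $\omega_v$.

Fix a lattice in $W$. A finite place is called \emph{unramified} if it is odd, if $E/F$, $\psi$ and $\xi$ are unramified there, if $\delta$ is a unit and if the lattice is self-dual. The characteristic function $f_v^0$ of $\g(\mathcal O_v)$ is then fixed by $G(\mathcal O_v)^2$.

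\begin{lem}\label{lem:conj}
We have $\overline{\omega(g,g')f}=\omega(g',g)\bar f$, locally and globally.
\end{lem}

\begin{proof}
We work at one place. Let $\mathsf c$ be complex conjugation of functions. It suffices to prove that $\mathsf c\,\omega(g,1)\mathsf c=\omega(1,g)$. Since $\mathsf c\calH(w)\mathsf c=\calH(-w^*)$, both operators lift $w\mapsto wg^{-1}$. Hence $\mathsf c\,\omega(g,1)\mathsf c=\nu(g)\omega(1,g)$ for a continuous character $\nu$. Taking inverses and using unitarity, we get
\[
{}^t\omega(g,1)=\nu(g)^{-1}\omega(g,g)^{-1}\omega(g,1).
\]
Suppose that the map $w\mapsto gwg$ has no non-zero fixed vector, which holds for a dense set of $g$. The Lagrangian $\delta\g$ consists of the self-adjoint elements, so it is then transverse to $g\delta\g$. Therefore $\omega(g,1)$ is an integral operator, whose kernel is a non-zero constant times $\psi$ of a quadratic form. Comparing the kernels of the two sides at $(0,0)$ gives $\nu(g)=1$.
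\end{proof}

\subsection{The kernels}\label{par:kernels}
For a parabolic subgroup $P$ of $U$ and $x,y\in G(\A)$ put
\[
\vartheta_P(f)=\sum_{X\in\ml_{\tP}(F)}\int_{\nl_{\tP}(\A)}f(X+Y)\,dY,\qquad K_{f,P}(x,y)=\vartheta_P(\omega(x,y)f).
\]
We write $K_f=K_{f,U}$. By \eqref{eq:diag}, $K_{f,P}(x,x)$ is the function $\sum_\ol k_{f,P,\ol}(x)$ of \cite{Ch,Zy}. We also have
\begin{equation}\label{eq:homog}
K_{f,P}(ax,ay)=a^{2\rho_{\tP}}K_{f,P}(x,y),\qquad a\in A_P^\infty.
\end{equation}

\begin{lem}\label{lem:inv}
The function $K_{f,P}$ is left invariant under $M_{\tP}(F)N_{\tP}(\A)$ in each variable separately.
\end{lem}

\begin{proof}
Let $\W_0=\ml_{\tP}\oplus\delta\ml_{\tP}$ and $\W_+=\nl_{\tP}\oplus\delta\nl_{\tP}$. Then $\W_0\oplus\W_+$ is the associative algebra of endomorphisms preserving the flag and its orthogonal flag. The subspace $\W_+$ is both its radical and its orthogonal for $\langle\!\langle\,,\rangle\!\rangle$. Integrating first over $\delta\nl_{\tP}$ and then over $\nl_{\tP}$, we find
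\[
\vartheta_P(f)=\int_{[\W_+]}\vartheta(\calH(w)f)\,dw.
\]
So $\vartheta_P$ is invariant under $\tP(F)^2$.

Up to a scalar, $\vartheta_P$ is the only tempered distribution fixed by $\calH(w)$ for all $w\in\W_0(F)\oplus\W_+(\A)$. Indeed, invariance under the multiplication operators forces such a distribution to be a distribution on the subgroup $\ml_{\tP}(F)\oplus\nl_{\tP}(\A)$, and invariance under the translations makes it a Haar measure.

For $u,u'\in N_{\tP}(\A)$ and $w$ as above, we have $uwu'^{-1}\in w+\W_+(\A)$. Hence $N_{\tP}(\A)^2$ acts on $\vartheta_P$ by a character. This character is trivial on rational points and invariant under conjugation by $A_P(F)$. As $A_P$ has no zero weight in $\nl_{\tP}$, it is trivial.
\end{proof}

By reduction theory, a point of $M_{\tP}(F)N_{\tP}(\A)\backslash G(\A)$ has a representative whose finite part lies in a fixed compact set. The archimedean Weil representation has moderate growth. Thus $K_{f,P}$ has moderate growth, with an exponent independent of $f$. Differentiating on the right only changes $f$, so the growth is uniform.

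\subsection{Cuspidal data}\label{par:data}
Let $\mathbf G$ be a connected reductive group with a parabolic subgroup $\mathbf P=\mathbf{MN}$. Fix a level. Let $\calT_N$ be the Fr\'echet space of smooth functions of this level on $\mathbf M(F)\mathbf N(\A)\backslash\mathbf G(\A)$ all of whose right derivatives are $O(\|x\|^N)$. We need the following form of Langlands' decomposition \cite[\S2.9, in particular Theorem 2.9.4.1]{BCZ}.

\emph{For every $N$ there is $N'$ such that the projectors $\varphi\mapsto\varphi_\chi$, indexed by the cuspidal data of $\mathbf G$, are continuous from $\calT_N$ to $\calT_{N'}$, and $\sum_\chi\varphi_\chi$ converges absolutely to $\varphi$ in $\calT_{N'}$. They commute with right translations, with left translations by $A_{\mathbf P}^\infty$ and with constant terms. The restriction of $\varphi_\chi$ to $[\mathbf M]$ is the sum of the components of $\varphi|_{[\mathbf M]}$ whose data map to $\chi$.}

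By the Banach--Steinhaus theorem, if $\nu$ is a continuous seminorm on $\calT_{N'}$, then $\varphi\mapsto\sum_\chi\nu(\varphi_\chi)$ is a continuous seminorm on $\calT_N$.

We apply this to $\mathbf G=G\times G$ and $\mathbf P=\tP\times\tP$, which Lemma \ref{lem:inv} allows. We obtain functions $K_{f,P,\chi}$ with sum $K_{f,P}$, and they still satisfy \eqref{eq:homog}.

\section{Convergence of the spectral kernel}

For a parabolic subgroup $Q$ and $x\in U(\A)$ put
\[
k^{Q,T}_{f,\chi}(x)=\sum_{P\subseteq Q}(-1)^{d_P-d_Q}\sum_{\gamma\in P(F)\backslash Q(F)}\hat\tau_P^Q(H_P(\gamma x)-T)\,K_{f,P,\chi}(\gamma x,\gamma x).
\]
The sums are finite. We write $k^T_{f,\chi}=k^{U,T}_{f,\chi}$.

\begin{theo}\label{thm:conv}
For all $Q$ and all sufficiently regular $T$ we have
\[
\sum_\chi\int_{\mathbf K}\int_{M_Q(F)\backslash M_Q(\A)^1}|k^{Q,T}_{f,\chi}(mk)|\,dm\,dk<\infty.
\]
\end{theo}

The projectors are not local, so estimates on the diagonal do not suffice. Nor is $K_{f,P}$ a constant term of $K_f$. We first compare the various $K_{f,P}$ on a whole Levi subgroup of $G\times G$.

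Let $R\subseteq P_2$ be parabolic subgroups. Put
\[
\vartheta_R^2=\sum_{R\subseteq P\subseteq P_2}(-1)^{d_P}\vartheta_P,\qquad D_R=\sum_{R\subseteq P\subseteq P_2}(-1)^{d_P}C_RK_{f,P},
\]
where $C_R$ is the constant term along $N_{\tR}\times N_{\tR}$. In the next two lemmas $b$ runs over the elements of $A_R^\infty$ with $b^\alpha\ge1$ for all $\alpha\in\Delta_R^{P_2}$, and $|b|$ is the product of these $b^\alpha$.

\begin{lem}\label{lem:scalar}
For every $r>0$ there is a continuous seminorm $\nu$ on $\calS(\g(\A))$ such that
\[
|\vartheta_R^2(\omega(b,b)f)|\le b^{2\rho_{\tR}}|b|^{-r}\nu(f).
\]
\end{lem}

\begin{proof}
This is the argument of \cite[\S3]{Zy}. For $X,Y\in\bar\nl_{\tR}(\A)$ and $Z\in\ml_{\tR}(\A)$ let
\[
\Phi(X,Z,Y)=\int_{\nl_{\tR}(\A)}f(X+Z+V)\psi(\tr VY)\,dV.
\]
By Poisson summation, $\vartheta_P(\omega(b,b)f)$ is the sum of
\[
b^{2\rho_{\tR}}\Phi(b^{-1}Xb,Z,b^{-1}Yb)
\]
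over the rational triples with $X,Y\in\ml_{\tP}$. The alternating sum retains those for which this holds with $P=P_2$ and with no smaller $P\supseteq R$.

The triples that contribute lie in a lattice, which depends only on the support and the smoothness of $f$ at the finite places. Conjugation by $b^{-1}$ dilates every weight component of $(X,Y)$. For each $\alpha\in\Delta_R^{P_2}$, some non-zero component is dilated by at least $b^{\alpha/2}$. The rapid decay of $\Phi$ gives the result.
\end{proof}

\begin{lem}\label{lem:vector}
For every $r>0$ there is $N$ such that the functions
\[
(m,m')\longmapsto b^{-2\rho_{\tR}}|b|^{r}D_R(bm,bm')
\]
on $[M_{\tR}\times M_{\tR}]$ stay in a bounded subset of $\calT_N$, when $b$ varies and $f$ stays in a bounded set.
\end{lem}

\begin{proof}
By Lemma \ref{lem:inv}, each $K_{f,P}$ with $P\subseteq P_2$ is left invariant under $N_{\tP_2}(\A)^2$. Hence $D_R(bm,bm')$ is the integral of
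\[
\vartheta_R^2\big(\omega(b,b)\,\omega(b^{-1}ub,b^{-1}u'b)\,\omega(m,m')f\big)
\]
over $u,u'$ in a fixed relatively compact subset of $(N_{\tR}\cap M_{\tP_2})(\A)$. The elements $b^{-1}ub$ and $b^{-1}u'b$ stay in a compact set. We may take $m,m'$ with finite parts in a compact set. Lemma \ref{lem:scalar} and the moderate growth of $\omega_\infty$ then bound our functions by $\|(m,m')\|^N\nu'(f)$, for some $N$ and some continuous seminorm $\nu'$. A right derivative in $(m,m')$ amounts to a change of $f$, so the same $N$ works for all derivatives.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
We have $K_{f,P,\chi}(xg,yg)=K_{\omega(g,g)f,P,\chi}(x,y)$. Since our estimates will be uniform for $f$ in bounded sets, we may ignore right translations by compact sets.

By Arthur's partition \cite[Lemma 6.4]{Ar}, applied to $M_Q$ as at the start of the proof of \cite[Th\'eor\`eme 3.1]{Zy}, it suffices to bound
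\[
\int F^{P_1}(x,T)\,\sigma_{P_1}^{P_2}(H_{P_1}(x)-T)\sum_\chi\Big|\sum_{P_1\subseteq P\subseteq P_2}(-1)^{d_P}K_{f,P,\chi}(x,x)\Big|\,dx
\]
for $P_1\subseteq P_2\subseteq Q$. The integral is over $(P_1\cap M_Q)(F)\backslash M_Q(\A)^1$, and $F^{P_1}$, $\sigma_{P_1}^{P_2}$ are Arthur's characteristic functions for $M_Q$.

Modulo $P_1(F)N_{P_2}(\A)$, a point of the support has the form $ag$, with $g$ in a fixed compact set and $a\in A_{P_1}^\infty$. By \cite[Lemma 6.1 and Corollary 6.2]{Ar} we have $a^\alpha\ge1$ for all $\alpha\in\Delta_{P_1}^{P_2}$, and $\|a\|$ is bounded by a constant times a fixed power of the product $|a|$ of these $a^\alpha$. So it is enough to prove that, for all $r$,
\begin{equation}\label{eq:goal}
\sum_\chi\Big|\sum_{P_1\subseteq P\subseteq P_2}(-1)^{d_P}K_{f,P,\chi}(a,a)\Big|\ll|a|^{-r}.
\end{equation}

For $R\supseteq P_1$ let $\Pi_R=\sum_{P_1\subseteq R'\subseteq R}(-1)^{d_{R'}-d_R}C_{R'}$. Then $\Pi_R=\Pi_RC_R$, and $C_P=\sum_{P_1\subseteq R\subseteq P}\Pi_R$ by M\"obius inversion. Moreover $C_PK_{f,P,\chi}=K_{f,P,\chi}$. It follows that
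\[
\sum_{P_1\subseteq P\subseteq P_2}(-1)^{d_P}K_{f,P,\chi}=\sum_{P_1\subseteq R\subseteq P_2}\Pi_R\big((D_R)_\chi\big).
\]
Fix $R$ and write $a=bb'$ with $b\in A_R^\infty$ and $b'\in A_{P_1}^\infty\cap M_R(\A)^1$. For $\alpha\in\Delta_{P_1}^R$ we have $b'^\alpha=a^\alpha\ge1$; let $|b'|$ be the product of these numbers. The vector $H_{P_1}(b')$ is then a non-negative combination of the corresponding coroots. So $b^\alpha\ge a^\alpha\ge1$ for the other $\alpha\in\Delta_{P_1}^{P_2}$. Thus Lemma \ref{lem:vector} applies to $b$, and $|a|\le|b||b'|$.

We claim that for all $N'$ and $r$ there is a continuous seminorm $\nu$ on the space $\calT_{N'}$ of $[M_{\tR}\times M_{\tR}]$ such that
\begin{equation}\label{eq:approx}
|\Pi_R\varphi(b',b')|\le|b'|^{-r}\nu(\varphi).
\end{equation}
This is trivial if $R=P_1$. Otherwise $\Pi_R=\prod_\alpha(1-C_{R_\alpha})$ on such functions, where the $R_\alpha$, $\alpha\in\Delta_{P_1}^R$, are the maximal parabolic subgroups of $R$ containing $P_1$. Choose $\alpha$ with $b'^\alpha$ maximal. The left side of \eqref{eq:approx} is at most a constant times the supremum of $|(\varphi-C_{R_\alpha}\varphi)(ub',u'b')|$ over $u,u'\in (N_{\tP_1}\cap M_{\tR})(\A)$. We apply the approximation by the constant term \cite[I.2.10]{MW} in one variable and then in the other. For every $r'$ it bounds this supremum by $(b'^\alpha)^{-r'}\|b'\|^{2N'}$ times a continuous seminorm of $\varphi$. The claim follows, because $\|b'\|$ and $|b'|$ are polynomially bounded in $b'^\alpha$.

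Given $r$, take $N$ from Lemma \ref{lem:vector} and $N'$ from paragraph \ref{par:data}. Apply \eqref{eq:approx} to the components of $(m,m')\mapsto D_R(bm,bm')$ and sum. We get
\[
\sum_\chi\big|\Pi_R\big((D_R)_\chi\big)(a,a)\big|\ll b^{2\rho_{\tR}}|b|^{-r}|b'|^{-r}\ll|a|^{r_0-r},
\]
with $r_0$ independent of $r$. This proves \eqref{eq:goal}.
\end{proof}

\section{The infinitesimal trace formula}

Let $J_\chi^{Q,T}(f)$ be the integral of $k^{Q,T}_{f,\chi}$ over the domain in Theorem \ref{thm:conv}, and let $J^T_\chi=J_\chi^{U,T}$.

\begin{theo}\label{thm:TF}
For all $f\in\calS(\g(\A))$ and all sufficiently regular $T$,
\[
\sum_\ol J_\ol^T(f)=\sum_\chi J_\chi^T(f).
\]
In the absolute case $J^T_\chi(f)$ is a polynomial in $T$. In the relative case it is a polynomial-exponential whose purely polynomial part is a constant $J_\chi(f)$, and
\[
\sum_\ol J_\ol(f)=\sum_\chi J_\chi(f).
\]
All these sums converge absolutely.
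\end{theo}

\begin{proof}
We have $\sum_\ol k^T_{f,\ol}=\sum_\chi k^T_{f,\chi}$ pointwise. The left side can be integrated term by term by \cite[Th\'eor\`eme 3.1]{Ch} and \cite[Th\'eor\`eme 3.1]{Zy}, and the right side by Theorem \ref{thm:conv}. This gives the first identity.

Fix a sufficiently regular $T'$. Arthur's functions $\Gamma'_Q(Y,X)$ are compactly supported in $Y\in\mathfrak a_Q$ and satisfy
\[
\hat\tau_P(Y-X)=\sum_{Q\supseteq P}(-1)^{d_Q}\hat\tau_P^Q(Y)\Gamma'_Q(Y,X)
\]
\cite[\S2]{Ar2}. Hence
\[
k^T_{f,\chi}(x)=\sum_Q\sum_{\gamma\in Q(F)\backslash U(F)}\Gamma'_Q(H_Q(\gamma x)-T',T-T')\,k^{Q,T'}_{f,\chi}(\gamma x).
\]
The function $k^{Q,T'}_{f,\chi}$ is left invariant under $N_Q(\A)$. By \eqref{eq:homog} it transforms under $A_Q^\infty$ by $2\rho_{\widetilde Q}$. The Iwasawa decomposition and Theorem \ref{thm:conv} therefore give
\begin{equation}\label{eq:Tdep}
J_\chi^T(f)=\sum_Qp_Q(T-T')\,e^{\underline\rho_Q(T')}J_\chi^{Q,T'}(f),\qquad p_Q(X)=\int_{\mathfrak a_Q}e^{\underline\rho_Q(Y)}\Gamma'_Q(Y,X)\,dY.
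\end{equation}
In the absolute case $\underline\rho_Q=0$ and $p_Q$ is a polynomial \cite[Lemma 2.2]{Ar2}. In the relative case $p_Q$ is a polynomial-exponential with constant purely polynomial part \cite[Lemme 4.3]{Zy}. The functions $p_Q$ do not depend on $\chi$, and their coefficients in \eqref{eq:Tdep} are absolutely summable. So we may take purely polynomial parts term by term.
\end{proof}

\section{The cuspidal terms}\label{sec:cusp}

\subsection{The theta operator}
For a cusp form $\varphi$ on $[G]$ put
\[
\Theta(f)\varphi(x)=\int_{[G]}K_f(x,y)\varphi(y)\,dy.
\]
Lemma \ref{lem:conj} gives $\overline{K_f(x,y)}=K_{\bar f}(y,x)$. So $\Theta(\bar f)$ is adjoint to $\Theta(f)$, and $\Theta(\bar f)\varphi$ is the complex conjugate of the usual theta lift $\int K_f(x,\cdot)\bar\varphi(x)\,dx$.

The cuspidal data with Levi subgroup $G\times G$ are the classes $\chi=\pi'\boxtimes\bar\pi$, with $\pi$ and $\pi'$ cuspidal. For such $\chi$ we have $K_{f,P,\chi}=0$ unless $P=U$. Therefore
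\begin{equation}\label{eq:cuspterm}
J_\chi^T(f)=\int_{[U]}K_{f,\chi}(x,x)\,dx,
\end{equation}
where $K_{f,\chi}$ is the kernel of the component of $\Theta(f)$ going from the $\pi$-isotypic space to the $\pi'$-isotypic space. It is rapidly decreasing with all its derivatives. In the absolute case \eqref{eq:cuspterm} vanishes unless $\pi'\simeq\pi$, and it is then the trace of that component.

The Howe duality theorem \cite{Ho,Mi,GT} says that for each irreducible $\pi_v$,
\[
\sum_{\pi'_v}\dim\mathrm{Hom}(\omega_v,\pi'_v\otimes\pi_v^\vee)\le1.
\]
We call $\pi_v$ \emph{$\theta$-fixed} if the term $\pi'_v=\pi_v$ is non-zero. So $K_{f,\pi\boxtimes\bar\pi}=0$ unless all $\pi_v$ are $\theta$-fixed. If they all are, then $K_{f,\pi'\boxtimes\bar\pi}=0$ for $\pi'\not\simeq\pi$. At finite non-split places the condition is governed by local root numbers \cite[\S4]{GI}. We only need the following cases.

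\begin{lem}\label{lem:fixed}
If $v$ is split, every irreducible $\pi_v$ is $\theta$-fixed. If $v$ is unramified, every unramified $\pi_v$ is $\theta$-fixed.
\end{lem}

\begin{proof}
Let $v$ be split. The two idempotents of $E_v$ give another polarization of $\W=\g\otimes_FE$. It is the image of ours under an element of $\mathrm{SL}_2(F_v)$ acting on $E_v$. The intertwiner between the two models is composed of Fourier transforms, dilations and multiplications by functions $\psi(t\tr X^2)$, so it commutes with \eqref{eq:diag}. Thus, in the new model,
\[
\omega(g,g')\Phi(Z)=\zeta(gg'^{-1})\,\Phi(g^{-1}Zg')
\]
for some character $\zeta$ of $\mathrm{GL}_n(F_v)$. The Godement--Jacquet integral $\int\Phi(Z)\zeta(Z)^{-1}\pi_v(Z)\,d^\times Z$, normalized by its $L$-factor \cite{GJ}, is a non-zero equivariant map.

Let $v$ be inert and unramified. The splitting of the second factor fixes $f_v^0$, so it is Kudla's unramified splitting. The unramified correspondence in equal rank preserves Satake parameters (\cite[Ch.~5]{MVW}, \cite[\S4]{GI}), and unramified representations are self-dual.
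\end{proof}

\subsection{Square roots of central values}
In this paragraph we assume that $W$ is anisotropic, or that $\pi$ is generic at some finite split place. Then $\Theta(f)\varphi$ is cuspidal for every $\varphi$ in the $\pi$-isotypic space. In the second case this follows from Rallis' tower property, since a generic representation of $\mathrm{GL}_n$ has no lift to $\mathrm{GL}_m$ for $m\le n-2$ \cite{Mi}.

Let $L(s,\pi)$ be the complete standard $L$-function of $\pi$ twisted by $\xi^{-1}$, as defined by the doubling method. Let
\[
Z_v^\natural(f_v,\varphi_v)=\frac{\prod_{j=1}^nL(j,\eta_v^j)}{L(\frac12,\pi_v)}\int_{G(F_v)}\langle\omega(g,1)f_v,f_v\rangle\overline{\langle\pi_v(g)\varphi_v,\varphi_v\rangle}\,dg
\]
be the normalized doubling integral, defined in general by analytic continuation. It equals $1$ for unramified unit vectors. We use the Rallis inner product formula in equal rank (\cite{Ic}, \cite[\S10]{Yam}; see also \cite[\S1]{GQT}). It states that there is a constant $c>0$, independent of $\pi$, such that for factorizable vectors
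\begin{equation}\label{eq:Rallis}
\|\Theta(\bar f)\varphi\|^2=c\,L(\tfrac12,\pi)\prod_vZ_v^\natural(f_v,\varphi_v).
\end{equation}
Moreover, the lift is non-zero if and only if $L(\frac12,\pi)\ne0$ and all the local lifts are non-zero \cite[\S10]{Yam}.

View $\pi_v\otimes\pi_v^\vee$ as a space of operators on $\pi_v$. Call a non-zero equivariant map $B_v:\omega_v\to\pi_v\otimes\pi_v^\vee$ \emph{normalized} if
\begin{equation}\label{eq:norm}
B_v(\bar f_v)=B_v(f_v)^*,\qquad\|B_v(\bar f_v)\varphi_v\|^2=|Z_v^\natural(f_v,\varphi_v)|.
\end{equation}
By Howe duality a normalized map is unique up to sign. We choose one for each $\pi_v$ that admits one. If $v$ and $\pi_v$ are unramified, then $\pm B_v(f_v^0)$ is the projector on the spherical line, and we choose the plus sign.

\begin{theo}\label{thm:sqrt}
Let $\pi$ be $\theta$-fixed. If $L(\frac12,\pi)=0$, then $\Theta(f)$ vanishes on the $\pi$-isotypic space, and we put $\lambda(\pi)=0$. Otherwise every $\pi_v$ admits a normalized map, and the isotypic space is an orthogonal sum of copies of $\pi$ stable under all $\Theta(f)$. On each copy
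\[
\Theta(f)=\lambda(\pi)\bigotimes_vB_v(f_v),
\]
where $\lambda(\pi)$ is real and $\lambda(\pi)^2=c\,|L(\frac12,\pi)|$.
\end{theo}

\begin{proof}
The first assertion follows from \eqref{eq:Rallis}. Suppose that $L(\frac12,\pi)\ne0$, and write the isotypic space as $\pi\otimes M$ with $M$ a finite-dimensional Hilbert space. By cuspidality and Howe duality, $\Theta(f)$ preserves it. By the criterion just recalled, $\Theta$ is not identically zero on it. The uniqueness of the local maps gives
\[
\Theta(f)=\Big(\bigotimes_vB_v(f_v)\Big)\otimes\Lambda,\qquad0\ne\Lambda\in\mathrm{End}(M),
\]
for some non-zero equivariant maps $B_v$, with $B_v(f_v^0)$ the spherical projector for almost all $v$.

By Lemma \ref{lem:conj}, $f_v\mapsto B_v(\bar f_v)^*$ is again equivariant. This defines an antilinear involution of the line of equivariant maps, so after rescaling we have the first condition in \eqref{eq:norm}. It already holds at almost all places, since $f_v^0$ is real. As $\Theta(\bar f)$ is adjoint to $\Theta(f)$, the operator $\Lambda$ is now self-adjoint.

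For a unit vector $m\in M$, formula \eqref{eq:Rallis} gives
\[
\|\Lambda m\|^2\prod_v\|B_v(\bar f_v)\varphi_v\|^2=c\,|L(\tfrac12,\pi)|\prod_v|Z_v^\natural(f_v,\varphi_v)|.
\]
Varying one place at a time, we see that the two sides of the second condition in \eqref{eq:norm} are proportional. The ratio is positive, and equal to $1$ for almost all $v$. After a real rescaling, the $B_v$ are the chosen normalized maps. Then $\|\Lambda m\|^2=c\,|L(\frac12,\pi)|$ for all unit vectors $m$. It remains to diagonalize $\Lambda$.
\end{proof}

From now on, sums over $\pi$ run over these copies. Theorems \ref{thm:TF} and \ref{thm:sqrt} prove \eqref{eq:main}.

\subsection{The relative case}
Let $\pi$ be one of these copies. Let $f$ be factorizable and finite under a maximal compact subgroup of $G(\A)^2$ containing $\mathbf K^2$. Then $B(f)=\bigotimes_vB_v(f_v)$ has finite rank, and by \eqref{eq:cuspterm} the contribution of $\pi$ is
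\[
\lambda(\pi)\sum_{\varphi}\int_{[U]}(B(f)\varphi)(x)\overline{\varphi(x)}\,dx,
\]
the sum being over an orthonormal basis of $\pi$. Each integral is a scalar product in $L^2([U])$. For an irreducible cuspidal $\sigma\subseteq L^2([U])$, let $J_\pi^\sigma(f)$ be the part coming from the subspace $\bar\sigma$.

\begin{cor}\label{cor:GGP}
Suppose that $\pi$ and $\sigma$ are everywhere tempered, and that their base changes are Hermitian Arthur parameters in the sense of \cite{BCZ}, with $\beta$ cuspidal constituents in total. Then
\[
J_\pi^\sigma(f)=2^{-\beta}\lambda(\pi)\,\frac{L(\frac12,\pi\times\sigma)\prod_{j=1}^nL(j,\eta^j)}{L(1,\pi\times\sigma,\mathrm{Ad})}\prod_v\sum_{\varphi_v,\varphi'_v}\mathcal P_v^\natural\big(B_v(f_v)\varphi_v\otimes\varphi'_v,\varphi_v\otimes\varphi'_v\big).
\]
Here $\mathcal P_v^\natural$ is the integral over $U(F_v)$ of the matrix coefficient of $\pi_v\otimes\sigma_v$, divided by the local factor of the displayed quotient of $L$-values. The sums run over orthonormal bases.
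\end{cor}

\begin{proof}
Let $\mathcal P$ be the period over $[U]$. Then
\[
J_\pi^\sigma(f)=\lambda(\pi)\sum_{\varphi,\varphi'}\mathcal P(B(f)\varphi\otimes\varphi')\overline{\mathcal P(\varphi\otimes\varphi')}.
\]
The Ichino--Ikeda formula \cite[Theorem 1.1.6.1]{BCZ} says that the Hermitian form $\mathcal P\otimes\overline{\mathcal P}$ equals $\prod_v\mathcal P_v^\natural$ times $2^{-\beta}$ times the quotient of $L$-values.
\end{proof}

\section{Definite unitary groups}\label{sec:def}

We now take the absolute case, with $F=\mathbb Q$, $\psi_\infty(t)=e^{2\pi it}$ and $W$ positive definite.

\subsection{The archimedean place}
Write $X\in\g(\mathbb R)$ as $X=i\sqrt{|\delta|/2\pi}\;x$, where $x$ is Hermitian with eigenvalues $x_1\ge\dots\ge x_n$, and put $|x|^2=\tr x^2$. The vacuum vector for the complex structure of $\W(\mathbb R)$ is $e^{-|x|^2/2}$. The Fock model is the space of polynomials $p$ on $M_n(\mathbb C)$, embedded by
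\[
p\longmapsto(e^{-\Delta/4}p)(x)\,e^{-|x|^2/2},
\]
where $\Delta$ is the Laplacian in $x$ \cite[Ch.~1 and 4]{Fo}. Up to characters, the two factors act on $p$ by left and right translations, in an order fixed by the sign of $\delta/i$. These characters are inverse to each other by \eqref{eq:diag}.

The Cauchy decomposition therefore gives $\omega_\infty=\bigoplus_\mu\tau_\mu\otimes\tau_\mu^\vee$, over the partitions $\mu$ with at most $n$ parts. Here $\tau_\mu$ is the representation of highest weight $\mu$, or its dual, twisted by a fixed power of the determinant. Let $d_\mu$ be its dimension. Let $h_l$ be the orthonormal Hermite functions, and put $l_i=\mu_i+n-i$ and
\[
f_\mu(X)=\frac{\det(h_{l_i}(x_j))}{\prod_{i<j}(x_i-x_j)}.
\]

\begin{lem}\label{lem:arch}
The function $f_\mu$ spans the line of conjugation-invariant vectors in $\tau_\mu\otimes\tau_\mu^\vee$. For $\theta$-fixed $\pi$ with $\pi_\infty=\tau_\mu$, the real number $\lambda_\fin(\pi)=\lambda(\pi)\tr B_\infty(f_\mu)$ satisfies
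\[
\lambda_\fin(\pi)^2=c'\,|L_\fin(\tfrac12,\pi)|,
\]
where $L_\fin$ is the finite part of $L$ and $c'>0$ is independent of $\pi$ and $\mu$.
\end{lem}

\begin{proof}
In the Fock model the invariant line is spanned by the Schur polynomial $\det(x_j^{l_i})/V$, with $V=\prod_{i<j}(x_i-x_j)$. The radial part of $\Delta$ is $V^{-1}(\sum_j\partial_j^2)V$, and $e^{-\partial^2/4}s^l$ is a multiple of the $l$-th Hermite polynomial. This proves the first assertion. By Weyl's integration formula, $\|f_\mu\|$ does not depend on $\mu$.

Identify $\tau_\mu\otimes\tau_\mu^\vee$ isometrically with $\mathrm{End}(\tau_\mu)$, with its Hilbert--Schmidt norm. By Schur's relations, the unnormalized doubling integral is a constant times $d_\mu^{-1}\|f^*\varphi\|^2$. So, up to a constant and a factor of modulus one,
\begin{equation}\label{eq:Binf}
B_\infty(f)=|L(\tfrac12,\tau_\mu)|^{-1/2}d_\mu^{-1/2}f.
\end{equation}
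Finally, $f_\mu$ is a scalar operator of modulus $\|f_\mu\|d_\mu^{-1/2}$.
\end{proof}

\begin{prop}\label{prop:lattice}
For every lattice $\mathcal L$ in $\g(\mathbb R)$ we have $\sum_{X\in\mathcal L}|f_\mu(X)|\ll k^{n^2/4}$, where $k=\mu_1+n$.
\end{prop}

\begin{proof}
We have $|h_l(s)|\ll(1+|s^2-2l-1|)^{-1/4}$ for all $s$. There is $\gamma>0$ such that $|h_l(s)|\ll e^{-\gamma s^2}$ for $s^2\ge4l+2$ \cite[\S1.5]{Th}. Also $h_l'=\sqrt{l/2}\,h_{l-1}-\sqrt{(l+1)/2}\,h_{l+1}$. Put
\[
\mathcal E_C(s)=\sum_{i=1}^n\sum_{j=0}^{n-1}k^{-j/2}\sup_{|u|\le C}|h^{(j)}_{l_i}(s+u)|.
\]
These estimates give, for fixed $C$ and $N$,
\begin{equation}\label{eq:env}
\int_{\mathbb R}\mathcal E_C(s)\big(1+|s|/\sqrt k\big)^N\,ds\ll k^{1/4}.
\end{equation}

Cut the sequence $x_1\ge\dots\ge x_n$ into clusters at the gaps larger than $1$. Within each cluster, replace the columns of the determinant by successive divided differences. This divides the determinant by the differences $x_i-x_j$ inside the clusters. A divided difference of order $j$ is at most $k^{j/2}\mathcal E_n(s)$, for any point $s$ of the cluster. So each pair in the same cluster costs a factor $\sqrt k$, and each other pair a factor $|x_i-x_j|^{-1}$. Hence
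\[
|f_\mu(X)|\ll\prod_j\mathcal E_n(x_j)\prod_{i<j}\frac{\sqrt k+|x_i-x_j|}{(1+|x_i-x_j|)^2}.
\]
When $x$ moves by at most $1$, so does each eigenvalue. The sum over $\mathcal L$ is therefore bounded by a constant times the integral over $\g(\mathbb R)$ of the right side, with $\mathcal E_{n+1}$ in place of $\mathcal E_n$. By Weyl's integration formula and \eqref{eq:env}, this is
\[
\ll\int_{\mathbb R^n}\prod_j\mathcal E_{n+1}(x_j)\prod_{i<j}\big(\sqrt k+|x_i-x_j|\big)\,dx\ll k^{n/4+n(n-1)/4}.\qedhere
\]
\end{proof}

\subsection{Sums of square roots}
Fix a factorizable function $f^\infty$ on the finite adelic points of $\g$, and define $S_\mu$ as in the introduction, the sum being over $\theta$-fixed $\pi$.

Normalize the measure on $\g(\mathbb R)$ so that $\|f_\mu\|=1$. For $0<t<1$, the operator acting by $t^{|\mu|}$ on $\tau_\mu\otimes\tau_\mu^\vee$ has Mehler's kernel
\[
M_t(x,x')=C(1-t^2)^{-n^2/2}\exp\Big(-\frac{1-t}{4(1+t)}|x+x'|^2-\frac{1+t}{4(1-t)}|x-x'|^2\Big),
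\]
with a constant $C>0$ \cite[\S1.1]{Th}. We put $\kappa=(1-t)^{-1}$.

\begin{theo}\label{thm:def}
We have
\begin{equation}\label{eq:ES}
S_\mu=\int_{[G]}\sum_{X\in\g(\mathbb Q)}f_\mu(X)f^\infty(y^{-1}Xy)\,dy,
\end{equation}
and $S_\mu\ll k^{n^2/4}$. There is $\gamma>0$ such that, as $t\to1$,
\begin{equation}\label{eq:bias}
\sum_\mu t^{|\mu|}f_\mu(0)S_\mu=C(1-t^2)^{-n^2/2}\big(2f^\infty(0)+O(e^{-\gamma\kappa})\big).
\end{equation}
If $f^\infty(0)\ne0$, a bound $S_\mu\ll k^\alpha$ can hold only for $\alpha\ge n(n-2)/4$.
\end{theo}

\begin{proof}
Formula \eqref{eq:ES} is \eqref{eq:main} for $f=f_\mu\otimes f^\infty$, by Lemma \ref{lem:arch}. The integral is a finite sum over a class set. Each function $X\mapsto f^\infty(y^{-1}Xy)$ on $\g(\mathbb Q)$ is bounded and supported on a lattice. So Proposition \ref{prop:lattice} gives the bound.

The function $M_t(\cdot,0)$ is conjugation-invariant, so it equals $\sum_\mu t^{|\mu|}f_\mu(0)f_\mu$, with convergence in the Schwartz space. Insert it in \eqref{eq:ES}. The term $X=0$ gives the main term of \eqref{eq:bias}, since $[G]$ has volume $2$. The other terms give the error.

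Finally $\sum_\mu t^{|\mu|}f_\mu(0)^2=M_t(0,0)$. If $f^\infty(0)\neq0$, the Cauchy--Schwarz inequality and \eqref{eq:bias} give $\sum_\mu t^{|\mu|}|S_\mu|^2\gg\kappa^{n^2/2}$. A bound $S_\mu\ll k^\alpha$ then forces $2\alpha+n\ge n^2/2$.
\end{proof}

For example, let $f^\infty$ be the characteristic function of the endomorphisms of a lattice. Then \eqref{eq:ES} is twice the average, over the lattices $L$ in its genus weighted by $|\mathrm{Aut}\,L|^{-1}$, of the sum of $f_\mu$ over the skew-adjoint endomorphisms of $L$. This is a formula of Eichler--Selberg type for square roots of central values.

\subsection{The signs}
Suppose that all primes are unramified outside a finite set $\Sigma$ of non-split primes. For $p\in\Sigma$ fix a $\theta$-fixed supercuspidal representation $\tau_p$. Let $\mathcal F_\mu$ be the family of $\pi$ which are unramified outside $\Sigma$ and have components $\tau_\mu$ at infinity and $\tau_p$ at $p\in\Sigma$. They are all $\theta$-fixed, by Lemma \ref{lem:fixed}. The relative signs of the $\lambda_\fin(\pi)$ within $\mathcal F_\mu$ do not depend on the signs chosen for the $B_v$.

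\begin{cor}\label{cor:signs}
Suppose that these families satisfy the convexity bound $L_\fin(\frac12,\pi)\ll k^{n/2+\varepsilon}$, as is the case when their members have cuspidal base change. Then, as $t\to1$,
\[
\sum_\mu t^{|\mu|}d_\mu\Big|\sum_{\pi\in\mathcal F_\mu}\lambda_\fin(\pi)\Big|\ll\kappa^{-n(n-3)/4+\varepsilon}\sum_\mu t^{|\mu|}d_\mu\sum_{\pi\in\mathcal F_\mu}|\lambda_\fin(\pi)|.
\]
In particular, for $n\ge4$ both signs occur in $\mathcal F_\mu$ for infinitely many $\mu$.
\end{cor}

\begin{proof}
For $p\in\Sigma$ the center of $G(\mathbb Q_p)$ is compact, so $\tau_p\otimes\tau_p^\vee$ is a direct summand of $\omega_p$. Let $f_p$ correspond to an orthogonal projector of rank one in this summand. Let $f_p=f_p^0$ for $p\notin\Sigma$. Then $S_\mu$ is a fixed non-zero multiple of $\sum_{\mathcal F_\mu}\lambda_\fin(\pi)$. Since $d_\mu\ll k^{n(n-1)/2}$, Theorem \ref{thm:def} shows that the left side is $O(\kappa^{3n^2/4+n/2})$.

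Next we compute the sum of $t^{|\mu|}\|K_{f_\infty\otimes f^\infty}\|^2$ in two ways, where $f_\infty$ runs over orthonormal bases of all the $\tau_\mu\otimes\tau_\mu^\vee$. By Theorem \ref{thm:sqrt} and \eqref{eq:Binf}, it is a constant times
\[
\sum_\mu t^{|\mu|}d_\mu\sum_{\pi\in\mathcal F_\mu}\lambda_\fin(\pi)^2.
\]
By the definition of $K_f$, it is a finite linear combination, with positive coefficients, of sums
\[
\sum_{X,X'\in\g(\mathbb Q)}\phi(X)\overline{\phi(X')}M_t(x,x').
\]
Here $\phi=\omega(y,y')f^\infty$ is a non-zero periodic function supported on a lattice. The terms $X=X'$ contribute $\asymp\kappa^{n^2}$, and the others are exponentially small. So the sum is $\asymp\kappa^{n^2}$.

The same estimate with $\sqrt t$ in place of $t$ shows that the weights with $|\mu|>\kappa^{1+\varepsilon}$ are negligible. For the others, $|\lambda_\fin(\pi)|\ll\kappa^{n/4+\varepsilon}$ after renaming $\varepsilon$. Hence
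\[
\sum_\mu t^{|\mu|}d_\mu\sum_{\pi\in\mathcal F_\mu}|\lambda_\fin(\pi)|\gg\kappa^{n^2-n/4-\varepsilon}.
\]
Comparing the two exponents gives both assertions.
\end{proof}

\end{document}
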